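\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fg}{\mathfrak g_0}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Spherically Symmetric Fundamental Solutions of Helmholtz Operators and the Classification of Even-Dimensional Harmonic Manifolds}
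\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Helmholtz operators $-\Delta\pm\beta^2$ of a Riemannian manifold have spherically symmetric fundamental solutions about every point exactly when the manifold is harmonic. We prove that every complete, simply connected harmonic manifold of even dimension is a Euclidean space, a rank-one symmetric space or a Damek--Ricci space. Nothing is assumed about curvature, isometries or quotients. In odd dimension $d$ the same holds unless the volume density is, up to scale, $\sinh^{d-1}r\cosh^kr$ with $k=2$, $k=4$, or $(d,k)=(15,6),(25,8)$. These cases are not settled here. The proof continues the distance function analytically across the boundary at infinity and shows that the complex manifold of pairs of conjugate points carries a flat geometric structure.
\end{abstract}

\noindent{\it Key words:} harmonic manifolds; fundamental solution; Helmholtz equation; Damek--Ricci spaces; Lichnerowicz conjecture; Clifford modules; holomorphic isometries

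\noindent{\it Mathematics Subject Classification:} 53C25; 53C24; 35A08; 35J05; 32V05

\section{Introduction}

In this paper we determine, in every even dimension, the complete simply connected Riemannian manifolds on which Helmholtz operators have spherically symmetric fundamental solutions. Cohl, Dang and Dunster \cite{CDD} computed such solutions in spaces of constant curvature, where isotropy reduces the Helmholtz equation to an ordinary differential equation in the geodesic distance. The manifolds on which this reduction is possible are the harmonic manifolds.

Lichnerowicz conjectured that harmonic manifolds are flat or locally symmetric of rank one. This is true in dimensions at most five \cite{Besse,Nik}, for compact simply connected manifolds \cite{Szabo}, and for compact manifolds of negative curvature \cite{BCG} (see also \cite{Knieper}). Damek and Ricci \cite{DR} found homogeneous counterexamples, and Heber \cite{Heber} showed that there are no other homogeneous ones. Whether nonhomogeneous harmonic manifolds exist is Question~(C) of Knieper and Peyerimhoff \cite{KP}. Theorem~\ref{main} shows that they do not exist in even dimensions, nor in dimensions $d\equiv1\pmod 8$ with $d\ne25$. For background we refer to \cite{BTV,Besse,KP}.

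The plan is the following. Section~\ref{sec2} collects facts about Clifford modules and proves a rigidity property of certain holomorphic maps from a ball to a Siegel space. In Section~\ref{sec3} we state the classification and expand the metric at a generic point at infinity. In Section~\ref{sec4} we continue the distance function to complex points, and show that the set on which its hyperbolic cosine vanishes produces maps of the kind studied in Section~\ref{sec2}. In Section~\ref{sec5} we prove that the singular locus of this set is flat, deduce the classification, and record the fundamental solutions. Appendix~\ref{app} contains the determination of the volume density.

\section{Clifford modules, Lagrangian subspaces, and notation}\label{sec2}

We write $\langle\,,\rangle$ for the complex bilinear extension of a Euclidean product and $(\,|\,)$ for a Hermitian product, linear in its first argument. On $K=\C^{k+1}$, with basis $e_0,\dots,e_k$, we write $\la\cdot e=\sum\la_\alpha e^\alpha$ and $q(\la)=\la\cdot\la$. A nonzero vector with $q(\la)=0$ is {\it null}.

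\subsection{Clifford modules}

Let $k\ge1$ and let $J_1,\dots,J_k$ be real, skew, anticommuting $p\times p$ matrices with $J_i^2=-I$. Then $p$ is even. It is divisible by $4$ if $k\ge2$, by $8$ if $k\ge4$ and by $16$ if $k\ge8$, and $p>4k-12$ if $k\ge9$. Let $\fv,\fv'$ be two copies of $\C^p$. For $X\in\fv$, $U\in\fv'$ put
\[
\ga_\la X=\Big(\la_0+\sum\la_iJ_i\Big)X\in\fv',\qquad \ga_\la U=\Big(\la_0-\sum\la_iJ_i\Big)U\in\fv,\qquad \la\cdot\mu(X,U)=\langle\ga_\la X,U\rangle .
\]
Thus $\ga_\la$ is symmetric on $\fv\oplus\fv'$ and $\ga_\la^2=q(\la)$. We abbreviate $\ga_\alpha=\ga_{e_\alpha}$ and $\ga_*=\ga_0\cdots\ga_k$.

Let $\fg$ be the Lie algebra of endomorphisms $A$ of $\fv\oplus\fv'\oplus K$ that preserve the summands and satisfy $A\mu(X,U)=\mu(AX,U)+\mu(X,AU)$. They act conformally on $K$, because $\la\cdot\mu$ degenerates exactly on the null cone. Hence $\fg=\spin(K)\oplus\mathfrak c\oplus\C$, where $\mathfrak c$ is the centralizer of $\spin(K)$ in $\gl(\fv)$, and $\C$ scales $\fv'$ and $K$.

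For null $\la$ let $P=P_\la=\ga_\la\fv'\subset\fv$ and $P'=\ga_\la\fv\subset\fv'$. These are the kernels of $\ga_\la$ and have dimension $p/2$. For $X\in P$, $Y\in\fv$, $A\in\fg$,
\begin{equation}\label{cliff}
\mu(X,\ga_\la Y)=2\langle X,Y\rangle\la,\qquad \mu(Y,\ga_\la Y)=\langle Y,Y\rangle\la,\qquad \ga_\la AX=-\ga_{A\la}X .
\end{equation}
After identifying $\fv'/P'$ with $P$ by $\ga_\la$, the map $\mu$ induces a skew map $\omega\colon P\times P\to\la^\perp/\la$.

\begin{defn}
The module is {\it generic} if either $k=3$ and $J_1J_2J_3\neq\pm I$, or $k\ge5$ and $(k,p)\ne(6,8),(7,8),(8,16)$.
\end{defn}

\begin{lem}\label{syz}
Let the module be generic and let $\la$ be null.
\begin{enumerate}
\item[$(i)$] If $\eta\colon\fv\to K$ is linear, $\eta|_P=0$, and $\eta(X)\cdot\mu(X,U)=0$ for all $X\in\fv$, $U\in P'$, then $\eta(\fv)\subset\C\la$.
\item[$(ii)$] If $t\colon P\times P\to\la^\perp/\la$ is bilinear and $t(X_1,Y)\cdot\omega(X_2,Y)$ is symmetric in $X_1,X_2$ for all $Y$, then $t=C\omega$ for a linear map $C$.
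\end{enumerate}
\end{lem}

\begin{proof}
Let $I(Y)=\omega(P,Y)^\perp$. The form $e\cdot\omega$ is nondegenerate unless $q(e)=0$. For $k=3$ the two null directions have complementary nonzero kernels, so $I(Y)=0$ for general $Y$. For $k\ge5$ the kernels have dimension $p/4$, so the same holds if $p/4+k-3<p/2$.

This leaves $(k,p)=(5,8),(7,16)$. If $k=7$ and the two summands of $\fv$ are inequivalent, then $P=\C^4\oplus\C^{4*}$, $\omega=X_1\wedge Y_1+*(X_2\wedge Y_2)\in\Lambda^2\C^4$, and again $I(Y)=0$ for general $Y$. In the two remaining cases
\[
P=P_+\oplus P_-,\qquad \omega(X,Y)=X_+\wedge Y_--Y_+\wedge X_-,
\]
where $P_\pm$ are complementary planes in $\C^4$ if $k=5$, and $P_\pm=\C^4$ if $k=7$. For general $Y$ the space $I(Y)$ is then spanned by $Y_+\wedge Y_-$, whose components have no common factor.

For (i), polarization with one argument in $P$ gives $\la\cdot\eta=0$, by \eqref{cliff}. So $\eta$ defines a linear section of $I$, with the roles of $\fv$ and $\fv'$ exchanged. Such a section is zero in all cases.

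For (ii), the choice $X_2=Y$ gives $t(Y,Y)\in I(Y)$. In the two special cases this means $t(Y,Y)=c\,Y_+\wedge Y_-$. The part of $t$ invariant under $(X_+,X_-)\mapsto(zX_+,X_-/z)$ also satisfies the hypothesis. Taking $X_1\in P_+$, $X_2\in P_-$ shows that it equals $C(X_+\wedge Y_-)-C^T(Y_+\wedge X_-)$ for some $C$. So $cI=C-C^T$ and $c=0$. Thus $t$ is skew in all cases. The tensor
\[
t(X_1,Y_1)\cdot\omega(X_2,Y_2)-\omega(X_1,Y_1)\cdot t(X_2,Y_2)
\]
is then skew in each of the pairs $(X_1,Y_1)$, $(X_2,Y_2)$, $(Y_1,Y_2)$, so it is a four-form. It changes sign when the indices $1,2$ are exchanged, so it vanishes. As the components of $\omega$ are linearly independent, $t=C\omega$.
\end{proof}

The {\it prolongation} of $\mathfrak h\subset\gl(\fv)$ is the space of linear maps $A\colon\fv\to\mathfrak h$ with $A(X_1)X_2=A(X_2)X_1$. If $\mathfrak h$ preserves a direct decomposition and $X$ lies in one summand, then $A(X)$ annihilates the other summands. In particular $\mathfrak c$ has zero prolongation for $k\ge2$.

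\begin{lem}\label{prol}
For a generic module with $k\ge5$, the prolongation of $\fg|_\fv$ is zero. If $k$ is even, the same holds for $\fg|_\fv+\{\ga_e\ga_*:e\in K\}$.
\end{lem}

\begin{proof}
Suppose that both half-spin representations occur in $\fv$, as they always do for $k\equiv1\pmod4$. Since $\spin(K)$ is simple, the preceding observation shows that $A$ takes values in $\mathfrak c$, so $A=0$.

Otherwise we must treat the irreducible algebra $\spin_N\oplus\gl_r$ acting on $r$ copies of a half-spin module, where $N=k+1$ for $k\equiv3\pmod4$ and $N=k+2$ for even $k$. By the classification of Cartan and Kobayashi--Nagano \cite{KN}, the irreducible algebras that contain the scalars and have nonzero prolongation are $\gl_n$, $\mathfrak{co}_n$ and $\mathfrak{csp}_n$ on $\C^n$, $\gl_a\oplus\mathfrak{sl}_b$ on $\C^a\otimes\C^b$, $\gl_n$ on $S^2\C^n$ and $\Lambda^2\C^n$, $\C\oplus\spin_{10}$ on $\C^{16}$, and $\C\oplus\mathfrak e_6$ on $\C^{27}$. For $N\ge8$ this allows only $r=1$ and $N=8,10$, which are the three excluded modules.
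\end{proof}

\subsection{Holomorphic families of Lagrangian subspaces}

The complexification of a real symplectic space carries a natural Hermitian form. If $\Lambda$ is a holomorphic family of complex Lagrangian subspaces, its derivative $d\Lambda(X)$ is a quadratic form on $\Lambda$. The families below are holomorphic isometries from a ball to a Siegel space, in the sense studied by Mok \cite{Mok}. We examine them by weighted expansions in the manner of Chern and Moser \cite{CM}.

\begin{prop}\label{ball}
Let $n\ge1$, $l\ge2$, $l\ne n+2$, and let $\phi=\re w-|X|^2$ on $\C\times\C^n$. Let $\Lambda(w,X)$ be a holomorphic family of Lagrangian subspaces of dimension $n+l$, defined near $0$. Suppose that the Hermitian form on $\Lambda$ is positive for $\phi>0$, has an $l$-dimensional kernel for $\phi=0$, and has determinant $\phi^l|u|^2$ in a holomorphic frame, with $u$ holomorphic and nonzero. Then the kernel has a complement in $\Lambda(0)$ on which $d\Lambda(X)$ vanishes for every $X\in\C^n$.
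\end{prop}

\begin{proof}
A complement determines linear coordinates $(e,e^*,z,z^*)$, with $e,e^*\in\C^l$ and $z,z^*\in\C^n$, in which the Hermitian form is $\re(e^*|e)+|z|^2-|z^*|^2$ and $\Lambda$ is given by
\[
e^*=Ze-\sqrt2\,Y^Tz,\qquad z^*=Tz+Ye/\sqrt2 .
\]
Here $Z,Y,T$ are holomorphic and vanish at $0$, and $Z,T$ are symmetric. The determinant is $\det(I-\bar TT)\det D$, where the Schur complement
\begin{equation}\label{schur}
D=\re\big[Z-\bar Y^T(I-T\bar T)^{-1}Y-Y^T(I-\bar TT)^{-1}\bar TY\big]
\end{equation}
is a real symmetric matrix. By hypothesis $D=\phi\tilde D$, and we may assume $\tilde D(0)=I$.

Give $X$ weight one and $w$ weight two. For real $e$ write
\[
Ye=\Gamma_eX+Q_e(X)+wy_e+\cdots,\qquad T=T_1(X)+T_2(X)+wT_0+\cdots,
\]
with $T_1$ linear and $Q_e,T_2$ quadratic. Weights one and two of \eqref{schur} give $Z=wI+\cdots$ and $|\Gamma_eX|=|e||X|$. A change of complement adds to $T_1$ an arbitrary sum of symmetric products $\sum b_i\odot\Gamma_iX$. Choose the complement that minimizes $\|T_1\|^2=\sum_a|T_1(\varepsilon_a)|^2$, where $\varepsilon_a$ is a unitary basis. Then
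\begin{equation}\label{tracefree}
\sum_a\overline{T_1(\varepsilon_a)}\,\Gamma_i\varepsilon_a=0,\qquad 1\le i\le l .
\end{equation}
We must show that $T_1=0$.

In weight three put $w=|X|^2+\ii t$. The terms containing $t$ show that the coefficient of $w$ in the weight three part of $e^TZe$ is $-2(\Gamma_eX|y_e)$. The terms of bidegree $(2,1)$ then give
\begin{equation}\label{w3}
2(Q_e(X)|\Gamma_e\tilde X)+\overline{T_1(\tilde X)}(\Gamma_eX,\Gamma_eX)+4(X|\tilde X)(\Gamma_eX|y_e)=0 .
\end{equation}
Fix an orthonormal pair $e_1,e_2$. We may assume that $\Gamma_1=I$ and that $\Gamma_2=\pm\ii$ on orthogonal complements $V_\pm$ of dimensions $r_\pm$. Extend the quadratic identity \eqref{w3} to $e=e_1\mp\ii e_2$, and take $X,\tilde X\in V_\pm$. The first term vanishes, and the trace of the second over $V_\pm$ vanishes by \eqref{tracefree}. So the second and third terms vanish separately. Hence
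\begin{equation}\label{ppp}
\overline{T_1(\tilde X)}(X,X)=0\qquad\text{for } X,\tilde X\in V_+\ \text{and for } X,\tilde X\in V_- ,
\end{equation}
and $(\Gamma_eX|y_e)=|e|^2(X|b)$ for some $b$. The automorphism $(w,X)\mapsto(w,X-wb)/(1-2(X|b)+|b|^2w)$ of the ball makes $y_e=0$ and does not change $T_1$. Then $\tilde D$ has no terms of weight one.

Let $h_i(X)$ be the part of bidegree $(1,1)$ of $\tilde D_{ii}(0,X)$. Since $\log\det\tilde D+\log\det(I-\bar TT)$ is pluriharmonic,
\begin{equation}\label{sumh}
\sum_ih_i(X)=|T_1(X)|^2 .
\end{equation}
The terms of bidegree $(2,2)$ in \eqref{schur} at $w=0$ give
\[
|X|^2h_i(X)=|Q_i(X)|^2+\big|\overline{T_1(X)}\Gamma_iX\big|^2+\re\overline{T_2(X)}(\Gamma_iX,\Gamma_iX).
\]
For $X\in V_\pm$ the unknown $T_2$ cancels in the sum over $i=1,2$. By \eqref{w3},
\[
|X|^2(h_1+h_2)(X)=\tfrac12\sum_a\big|\overline{T_1(\varepsilon_a)}(X,X)\big|^2+2\big|\overline{T_1(X)}X\big|^2,\qquad X\in V_\pm .
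\]
Let $t_{\alpha;\beta\gamma}$ be the squared norm of the block of $\overline{T_1(\cdot)}(\cdot,\cdot)$ on $V_\alpha\times V_\beta\times V_\gamma$. Average over the standard Gaussian measure on $V_+$. By \eqref{tracefree} and \eqref{ppp} we get $(r_++1)\tr_{V_+}(h_1+h_2)=t_{-;++}+2t_{+;+-}$. Adding the same formula for $V_-$ gives
\begin{equation}\label{avg}
\sum_\pm(r_\pm+1)\tr_{V_\pm}(h_1+h_2)=\|T_1\|^2 .
\end{equation}
If $l=2$, then $h_1+h_2$ is nonnegative with trace $\|T_1\|^2$, so \eqref{avg} forces $T_1=0$. If $l\ge3$, then $\Gamma_3$ exchanges $V_\pm$, so $r_\pm=n/2$. Summing \eqref{avg} over all pairs of indices and using \eqref{sumh} gives $l\|T_1\|^2=(n+2)\|T_1\|^2$.
\end{proof}

\section{Global analysis on harmonic manifolds}\label{sec3}

From now on $(M,g)$ is complete and simply connected, of dimension $d=m+1\ge2$, and $\rho$ is its geodesic distance.

\subsection{Spherically symmetric fundamental solutions}

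The manifold is {\it harmonic} if its volume element in geodesic polar coordinates about any point is $\theta(t)\,dt\,dv$, with $\theta$ independent of the direction $v$. The Helmholtz equation for a function $f(\rho)$ is $f''+(\Delta\rho)f'=\pm\beta^2f$. If $f(\rho)$ is a fundamental solution near its pole, then $f'$ vanishes on no interval. So $\Delta\rho$ depends only on $\rho$, which is harmonicity. Conversely, if $\Delta\rho=\theta'/\theta$, a suitable singular solution of this equation is a local fundamental solution.

\begin{thm}\label{main}
Let $M$ be a complete, simply connected harmonic manifold of even dimension. Then, up to scale, $M$ is isometric to a Euclidean space, a rank-one symmetric space or a Damek--Ricci space. The same holds in odd dimension $d$ unless, after rescaling, $\theta(t)=\sinh^{d-1}t\cosh^kt$ and
\[
k=2,\ d\equiv3\ (\mathrm{mod}\ 4);\qquad k=4,\ d\equiv5\ (\mathrm{mod}\ 8);\qquad\text{or}\qquad(d,k)=(15,6),(25,8).
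\]
\end{thm}

Harmonic manifolds are Einstein, hence real analytic, and $\theta$ does not depend on the center. If $M$ is compact, it is symmetric of rank one \cite{Szabo}. Otherwise it has no conjugate points and its exponential maps are diffeomorphisms \cite[Chapter~6]{Besse}. We assume henceforth that $M$ is harmonic, noncompact and not flat.

\subsection{Damek--Ricci spaces}

The Damek--Ricci space of a Clifford module is the half-space of points $x=(a,X,Z)\in\R_+\times\R^p\times\R^k$ with the metric
\begin{equation}\label{g0}
g_0=\frac{da^2+\sum_i(dZ_i+\langle J_iX,dX\rangle)^2}{4a^2}+\frac{|dX|^2}{2a}.
\end{equation}
It has a transitive group of affine isometries, which includes the dilations $\delta_\ep(a,X,Z)=(\ep^2a,\ep X,\ep^2Z)$. Weights will refer to these dilations. For $y=(a',X',Z')$ one has \cite{BTV,CDKR}
\begin{equation}\label{W0}
\cosh^2\rho(x,y)=\frac{W_0(x,y)}{4aa'},\qquad W_0=q(\xi^0),\qquad \xi^0=c+c'-\mu(X,X'),
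\end{equation}
where $c=(a+\frac12\langle X,X\rangle,Z)$ and $c'=(a'+\frac12\langle X',X'\rangle,-Z')$.

The geodesics from $y=(1,0,0)$ are given by the Cayley transform. For a real unit vector $(\la,V)\in K\oplus\fv'$, put $s=\tanh t$ and $\ell=e_0+s\la$. Then
\begin{equation}\label{geo}
\xi^0=\frac{2\ell}{q(\ell)},\qquad X=\frac{\sqrt2\,s\,\ga_\ell V}{q(\ell)},\qquad a=\frac{1-s^2}{q(\ell)} .
\end{equation}
The map $s(\la,V)\mapsto x$ is birational, with inverse $\ell=2\xi^0/W_0$, $sV=\ga_\ell X/\sqrt2$.

\subsection{Jacobi tensors and the volume density}

Fix $o\in M$ and a unit vector $v\in T_oM$. Let $A,B$ be the Jacobi tensors along $\exp_o(tv)$, in a parallel frame of $v^\perp$, with $A(0)=B'(0)=0$ and $A'(0)=B(0)=I$. Then $\theta=\det A$. The matrix $S=S_v=-A^{-1}B$ is symmetric, and
\begin{equation}\label{Sprime}
S'=(A^TA)^{-1},\qquad S(t)=-t^{-1}I+\tfrac13tR_v+O(t^2),
\end{equation}
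where $R_v$ is the Jacobi operator. The inverse metric in polar coordinates is $\partial_t^2+S_v'(t)$. The Jacobi tensor that vanishes at $t'$ with derivative $I$ is $A(t)(S(t)-S(t'))A(t')^T$. This gives Nikolayevsky's identity \cite{Nik}
\begin{equation}\label{det}
\theta(t)\theta(t')\det\big(S(t)-S(t')\big)=\theta(t-t').
\end{equation}
Differentiating at $t'=0$ gives $\tr S=-\theta'/\theta$.

\begin{thm}\label{density}
After rescaling the metric the following hold.
\begin{enumerate}
\item[$(i)$] $\theta(t)=\sinh^mt\cosh^kt$ for an integer $1\le k\le m$, and the sectional curvature is at least $-4$.
\item[$(ii)$] $S_v(t)$ is a semialgebraic function of $(v,e^t)$ for $t>0$.
\item[$(iii)$] For $v$ in a dense open set, $S_v$ extends holomorphically to $0<\im t<\pi/4$, with $\im S_v>0$. It extends across the line $\im t=\pi/4$ outside a discrete set, and there $\dim\ker\im S_v=k$.
\end{enumerate}
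\end{thm}

The proof is given in Appendix~\ref{app}. Put $p=m-k$. By \eqref{Sprime} the Ricci curvature is $-p-4k$. If $p=0$, the curvature is therefore constant, so we assume $p>0$.

\subsection{The metric near a generic point at infinity}

\begin{lem}\label{bdy}
Let $a=e^{-2t}$. Near some point $(0,v_0)$ we have $g^{-1}=4a^2\partial_a^2+a\cH(a,v)$, where $\cH$ is real analytic, $\cH(0,v)$ has rank $p$, and $\partial_a\cH(0,v)$ is positive definite on the kernel of $\cH(0,v)$.
\end{lem}

\begin{proof}
Let $E(a)=\int_t^\infty S'$. The formula for $\tr S$ and Rauch's theorem give $ca^2\le E\le Ca$. By Theorem~\ref{density}(ii) and Puiseux's theorem with parameters \cite{Paw}, near a general $v_0$ there is a convergent expansion $E=\sum_{\alpha\ge1}E_\alpha(v)a^\alpha$, with exponents in $\frac1N\mathbf Z$ and analytic coefficients. We may assume that Theorem~\ref{density}(iii) holds near $v_0$, so that $\im E>0$ for $0<\arg a<\pi/2$. By \eqref{det},
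\begin{equation}\label{detE}
\det(E(b)-E(a))=(b-a)^m(b+a)^ku(a)u(b),
\end{equation}
with $u$ holomorphic and nonzero near $0$.

Fix $v$. The matrices $E(b)^{-1/2}E(bz)E(b)^{-1/2}$ lie between $0$ and $I$ for $0<z\le1$, and their terms with $\alpha>2$ tend to zero with $b$. So along a sequence $b\to0$ they converge termwise to a finite sum $G(z)=\sum_{1\le\alpha\le2}G_\alpha z^\alpha$. By \eqref{detE},
\[
\det(I-G(z))=(1-z)^m(1+z)^k,\qquad\det G(z)=z^{m+k}.
\]
The first identity gives $\tr G_\alpha=0$ for $1<\alpha<2$. Since $\im G(\ii z)\ge0$ for all $z>0$, the last nonzero $G_\alpha$ with $\alpha<2$ is semidefinite. Hence $G=zG_1+z^2(I-G_1)$, and the second identity shows that $G_1$ is a projection of rank $p$. So $E_1$ has rank at least $p$. Equality holds because $E\ge ca^2$ and $\det E\asymp a^{m+k}$. Also $E(b)\sim bE_1+b^2E_2$ as quadratic forms along the sequence, so $E_2>0$ on $\ker E_1$.

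In a suitable basis, with $N_b=\operatorname{diag}(b^{-1/2}I_p,b^{-1}I_k)$, it follows that $N_bE(bz)N_b\to\operatorname{diag}(zI_p,z^2I_k)$, and that each term with nonintegral exponent tends to zero. Suppose that such terms exist. Continuing $z$ once around $0$ then changes $N_bE(bz)N_b$ by $b^\nu\Xi(z)+o(b^\nu)$, where $\nu>0$ and $\Xi\ne0$ has entries $\Xi_{ij}z^{\alpha_{ij}}$. Continuing the other way gives the complex conjugate. The right side of \eqref{detE} is single-valued. So the mixed second difference of $\log\det$ at $z=2$ and $z=1$ vanishes, and
\[
\tr\big(\Delta_0^{-1}\Xi(2)\Delta_0^{-1}\overline{\Xi(1)}\big)=0,\qquad\Delta_0=\operatorname{diag}(I_p,3I_k).
\]
The left side is positive, a contradiction. So all exponents are integers, and $\cH=2\,\partial_aE$ has the stated properties.
\end{proof}

Write $\cH(0,v)$ as twice a sum of squares of $p$ analytic vector fields. There are coordinates $(X,Z)$ centered at $v_0$ in which these fields are $\partial_{X_j}-\sum_i(J_iX)_j\partial_{Z_i}$ modulo terms of higher weight, with $J_i$ skew, and in which $\partial_a\cH(dZ_i,dZ_j)=4\delta_{ij}$ at the origin. Then $g_\ep=\delta_\ep^*g$ has inverse $4a^2\partial_a^2+a\cH_\ep$, where $\cH_\ep$ is holomorphic in $\ep$ near $0$ on bounded subsets of $\C^d$, and $g_0$ has the form \eqref{g0}.

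For orthonormal vectors, $g_0$ has $\operatorname{Ric}(Z,Z)=|J_Z|^2-2p-4k$ and $\sec(X,Y)=-1-3\sum\langle J_iX,Y\rangle^2$, where $J_Z=\sum Z_iJ_i$. As $g_0$ is a limit of the $g_\ep$, the matrix $J_Z$ has squared Hilbert--Schmidt norm $p$ and operator norm at most one. So $J_Z^2=-I$, and $g_0$ is a Damek--Ricci metric.

\section{The distance function in the complex domain}\label{sec4}

\subsection{Continuation across the boundary}

Put $W(x,y)=4aa'\cosh^2\rho(x,y)$.

\begin{thm}\label{Wthm}
The function $W$ extends holomorphically to a neighborhood of $0$ in $\C^d\times\C^d$, with lowest weight part $W_0$. Moreover $W=q(\xi)$ for a holomorphic $K$-valued function $\xi$ with lowest weight part $\xi^0$.
\end{thm}

\begin{proof}
Near the real diagonal, the corresponding function for $g_\ep$ is $W_\ep=\sum\ep^j\psi_j$, where $\psi_j$ is symmetric and homogeneous of weight $4+j$. We show by induction that $\psi_j$ is a polynomial. By symmetry it suffices to show this in $x$, with a degree bound independent of $y$. After an isometry of $g_0$ we may take $y=(1,0,0)$.

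{\it Step 1: geodesics cross the boundary.} Along a geodesic approaching $a=0$, with tangential momentum $\pi$, we have $\dot a=-2a\sqrt{1-a\cH_\ep(\pi,\pi)}$. The right sides of the other Hamilton equations are divisible by $a$. With $\zeta=e^{-2t}=(1-s)/(1+s)$ as time and $a/\zeta$ as unknown, the system is regular at $\zeta=0$. The arc \eqref{geo}, $0\le s\le\infty$, is bounded unless $\la\in\R_{\le0}e_0$. So each bounded arc perturbs holomorphically in $\ep$, and $W_\ep=4aa'/(1-s^2)$ continues along it for $s<\infty$.

{\it Step 2: the endpoint.} By Theorem~\ref{density}(iii), there are $k$ independent Jacobi fields that vanish at both $\zeta$ and $-\zeta$, for $\zeta$ small and imaginary. This holds first for $\ep>0$ and general directions. By continuity and analytic continuation it holds at $\zeta=1$ for all the arcs and all small $\ep$. So the map from initial directions to the endpoint $s=\infty$ has rank at most $p$.

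For $\ep=0$ this map is a submersion onto $\{\xi^0=0\}$. Its fibers are the great $k$-spheres $V=\ga_\la X/\sqrt2$, each with one point removed, so they are connected. Let $\la\notin\R e_0$, and join $\pm(\la,V)$ by a path in their fiber. Near this path the perturbed map has constant rank. Its image is a $p$-dimensional submanifold $N_y^\ep$, which the geodesics meet orthogonally by the Gauss lemma. Its normal spaces are nondegenerate, as they are for $\ep=0$. So the squared distance $\varrho^2$ to $N_y^\ep$ is holomorphic, and along both arcs $W_\ep=-4aa'\sinh^2\varrho$ near the endpoint. Hence $\psi_j$ is analytic and single-valued along the closed curve \eqref{geo}, $s\in\R\cup\{\infty\}$.

{\it Step 3: polynomiality.} The equation $|\nabla\rho|=1$ reads
\[
4aW_a^2-8WW_a+\cH(dW,dW)+16a'W=0 .
\]
Along \eqref{geo}, its term of order $\ep^j$ is
\[
\frac d{ds}\,\frac{q(\ell)\psi_j}{s}=\frac{q(\ell)f_j}{s^2},
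\]
where $f_j$ is a polynomial in $x$ by induction. The right side is rational in $s$. By Step~2 it has no residue at $0$ or $\infty$, and no period around either half-plane. Each half-plane contains one root of $q(\ell)$, so all residues vanish. Thus $q(\ell)^N\psi_j$ is a polynomial in $s$ of degree at most $2N$, with $N$ independent of the direction. It is analytic in $s(\la,V)$ near $0$, so it is a polynomial in that vector. Inverting \eqref{geo}, we see that $\psi_j$ is a polynomial in $x$ divided by a power of $W_0$. Every irreducible component of $\{W_0=0\}$ passes through the endpoint, where $\psi_j$ is holomorphic. So $\psi_j$ is a polynomial.

{\it Step 4: convergence.} Cauchy's estimates give $|\psi_j|\le C^{j+1}$ on some complex ball. Since $\deg\psi_j\le4+j$, the Bernstein--Walsh inequality gives such a bound on the unit ball. So $W=\sum\psi_j$ converges near $0$. The Hessian of $W$ in $c$ is nondegenerate at $0$. By Step~2, $W$ and $dW$ vanish on an open subset of the manifold $\{\partial_cW=0\}$, hence on all of it. The Morse lemma with parameters gives $\xi$.
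\end{proof}

We call $\cN=\{\xi=0\}$ the {\it incidence manifold}, and write $\cN_0=\{\xi^0=0\}$. Replacing $g$ by $g_\ep$, we assume that $W$ and $\xi$ are as close as needed to $W_0$ and $\xi^0$ on a fixed large polydisc. Points $(x,\bar x)$ will be called {\it real}. At these points $W$ is real, and we may choose $\xi$ so that it lies in $\R\oplus\ii\R^k$. Vectors $\la$ in this Lorentzian space will also be called real.

\begin{rem}
In the model, the set on which $\xi^0(x,\bar x)$ lies in the forward cone is a Siegel domain, with K\"ahler potential $-\log W_0(x,\bar x)$. Complex domains attached to Damek--Ricci spaces were studied by Camporesi and Kr\"otz \cite{CK}.
\end{rem}

\subsection{Faces}

Put $n=p/2$. Write $f_1\doteq f_2$ if $f_1/f_2$ is a product of nonvanishing holomorphic functions of $x$ and of $y$. In parallel orthonormal frames, the determinant of $-\frac12\partial_x\partial_y\log\cosh^2\rho$ is $\cosh^{-2}\rho\,\tanh^m\rho/\theta(\rho)$. The volume density in our coordinates is a unit times $a^{-n-k-1}$. Therefore
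\begin{equation}\label{MA}
\det(\partial_x\partial_y\log W)\doteq W^{-n-k-1},\qquad\det\mathbf M\doteq W^{n+1},\qquad\mathbf M:=\begin{pmatrix}W&W_y\\W_x&W_{xy}\end{pmatrix}.
\end{equation}
Consider the $2d$-dimensional manifold
\[
\cY=\{(x,y,\la,\phi):\ \la\text{ null},\ \xi(x,y)=\phi\la\},
\]
with the maps $\sigma=\la\cdot d_x\xi$ and $\sigma'=-\la\cdot d_y\xi$ to $T^*\C^d$. The form $\la\cdot d\xi$ vanishes on $\cY$, so $\cY$ is a homogeneous canonical relation. Where $\phi\ne0$ it is the conormal bundle of $\{W=0\}$.

\begin{lem}
The maps $\sigma$ and $\sigma'$ have constant corank $n+1$.
\end{lem}

\begin{proof}
This is true in the model, so the corank is at most $n+1$. Where $\phi\neq0$ it equals the corank of $\mathbf M$, which is Hermitian at real points. Take a short real segment that crosses the boundary of the model domain at a smooth point. In the model, $\mathbf M$ has signature $(1,d)$ inside, corank $n+1$ at the crossing, and determinant vanishing to order $n+1$. So $n+1$ negative eigenvalues change sign along the segment, and this persists under perturbation. By \eqref{MA} they all change sign at the single zero of $W$. Analytic continuation gives the claim on $\cY$.
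\end{proof}

We use the standard description of canonical relations of constant rank \cite[Section~21.2]{Hor}. The images $\Sigma,\Sigma'$ of $\sigma,\sigma'$ are conic and coisotropic, and $\cY$ identifies their symplectic reductions. Thus $\cY$ is foliated by products $F\times F'$ of characteristic leaves of dimension $n+1$. We call these leaves {\it faces} and identify them with their projections to $\C^d$. In the model, the faces through the origin have coordinates $(a,X)\in\C\times P$ and $(a',X')\in\C\times P'$, and for $\la_0=1$ one has $\phi=a+a'-\langle X,X'\rangle$.

\begin{lem}\label{proj}
There are local biholomorphisms of $F$ and $F'$ into dual projective spaces such that $\phi$ is, up to $\doteq$, the natural pairing.
\end{lem}

\begin{proof}
The function $\varphi=W/(4aa')$ satisfies $|\nabla_x\varphi|^2=4\varphi(\varphi-1)$. Differentiate in $y$. On $\{\varphi=0\}$ the field $\nabla_x\varphi$ is tangent to this hypersurface, and the derivative of $d_y\varphi$ along it is $-2d_y\varphi$. On $F\times F'$ we have $d\varphi=\frac{\phi}{2aa'}(\sigma,-\sigma')$. So $g^{-1}\sigma$ is tangent to $F$, and $(g^{-1}\sigma)(\phi/a)=-4a'$. By Lemma~\ref{bdy}, $g^{-1}\sigma=a\mathcal E$ for a holomorphic vector field $\mathcal E$ on $F$, and $\mathcal Ea=\alpha a$ with $\alpha=4\sigma(\partial_a)$. Hence
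\[
(\mathcal E-\alpha)\phi=-4a' .
\]
In the model with $\la_0=1$, we have $\alpha=4$, and $\mathcal E$ is four times the Euler field of $(a,X)$. So on nearby faces $\mathcal E$ has a zero, at which $\alpha$ and all eigenvalues of $\mathcal E$ are close to $4$. A function $u$ with $(\mathcal E-\alpha)u$ constant is then determined by its $1$-jet at this zero. Hence $\phi=\sum_{j=0}^{n+1}u_j(x)u_j'(y)$. The bordered mixed Hessian of $\phi$ is nondegenerate, as in the model, so $[u]$ and $[u']$ are local coordinates.
\end{proof}

Fix $F\times F'$. In the tangent space of the reduction, let $\mathbb V$ be the kernel of the Liouville form modulo the Euler vector. It is symplectic, of dimension $2(n+k-1)$. The fibers $\Sigma_x=\Sigma\cap T_x^*\C^d$ define Lagrangian subspaces $\Lambda(x)=T_\sigma\Sigma_x/\C\sigma$ of $\mathbb V$, for $x\in F$. Likewise we have $\Lambda'(y)$ for $y\in F'$. The conormal space of $\Sigma_x$ at $\sigma$ is $T_xF$, and
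\begin{equation}\label{II}
d\Lambda(\nu)\ \text{is, up to sign, the second fundamental form of $\Sigma_x$ in the direction }\nu\in T_xF .
\end{equation}
Indeed, $\nu$ comes from the Hamiltonian field of a function vanishing on $\Sigma$, and both forms are given by the fiber Hessian of that function.

\begin{lem}\label{pair}
The determinant of the symplectic pairing of $\Lambda(x)$ with $\Lambda'(y)$ is $\doteq\phi^{k-1}$.
\end{lem}

\begin{proof}
Choose coordinates $(z,t,\mathbf u)$ with $F=\{t=0,\ \mathbf u=0\}$ and $\sigma=dt$ along $F$. Choose primed coordinates for $F'$ and $-\sigma'$ in the same way. Give $t,t'$ weight two and $\mathbf u,\mathbf u'$ weight one. Modulo higher weight, $W=2\phi\,(t+t'+\mathcal L)$, where $\mathcal L$ is a quadratic form in $(\mathbf u,\mathbf u')$ with coefficients depending on $(z,z')$. Let $L$ be its mixed block. At $\mathbf u=\mathbf u'=0$, the leading term of $\det(\partial_x\partial_y\log W)$ is
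\[
-\det(\partial_z\partial_{z'}\log\phi)\,\det L\,(t+t')^{-n-k-1}.
\]
The first factor is $\doteq\phi^{-n-2}$ by Lemma~\ref{proj}. So \eqref{MA} gives $\det L\doteq\phi^{1-k}$. The form $\mathcal L$ generates the linear canonical transformation between the two descriptions of $\mathbb V$. Hence the pairing, in the frames $d\mathbf u$ and $d\mathbf u'$, has determinant $\pm\det L^{-1}$.
\end{proof}

Let $\cD,\cD'\subset T\cN$ be tangent to the fibers of the projections to $y$ and to $x$. They are integrable of rank $p$. The Lie bracket gives a {\it Levi form} $\cD\times\cD'\to T\cN/(\cD+\cD')\cong K$. For null $\la$, its $\la$-component has the $n$-dimensional kernel $\cD\cap TF$. So the determinant of this component is a multiple of $q(\la)^n$, and $q(\la)$ times its inverse is linear in $\la$. Thus the Levi form is that of a Clifford module. By continuity it is isomorphic to $\mu$ at every point.

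The cones $\Sigma,\Sigma'$ consist of the conormals of $\cN$ for which the Levi form degenerates. Therefore $\cN$, with its two projections, determines the faces and the hypersurface $\{W=0\}$.

\section{Flatness of the incidence manifold and the classification}\label{sec5}

\begin{thm}\label{flat}
Suppose that $k\ne2,4$ and $(k,p)\ne(6,8),(8,16)$. Then there are germs of biholomorphisms $\Phi,\Phi'$ of $(\C^d,0)$ such that $\Phi\times\Phi'$ maps $\cN$ to $\cN_0$.
\end{thm}

The two copies of $\C^d$ are the leaf spaces of $\cD'$ and $\cD$. So it suffices to show that $(\cN,\cD,\cD')$ is locally isomorphic to the model. This occupies the next three subsections.

We will use faces through real points with real $\la$. For these $F'=\bar F$, the space $\mathbb V$ has a real structure, and $\Lambda'(\bar x)=\overline{\Lambda(x)}$. By Lemma~\ref{proj}, the set $\{\phi(x,\bar x)>0\}$ is locally a ball. The Hermitian form on $\Lambda(x)$ has determinant $\phi^{k-1}|u|^2$ by Lemma~\ref{pair}. It is definite for $\phi>0$, as in the model, and for $\phi=0$ its kernel is $\la^\perp/\la$. Any holomorphic identity proved at these real points extends by analytic continuation.

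\subsection{The modules of symmetric type}

Let $k=1$. In the notation of Proposition~\ref{ball}, $\log\det(I-\bar TT)$ is pluriharmonic and $T(0)=0$, so $T=0$. By \eqref{II}, both components of $\Sigma_x$ are linear. So the two families of faces form transversal foliations, and give product coordinates $x=(x_+,x_-)$, and similarly $y=(y_+,y_-)$. Each component of $\{W=0\}$ is a union of products of faces of one family. So one component is a hypersurface in $(x_+,y_+)$, and the other is a hypersurface in $(x_-,y_-)$. Each is the set $\{\phi=0\}$ in a product of faces of the other family, hence is the incidence of points and hyperplanes, by Lemma~\ref{proj}. The same holds for $W_0$, which proves Theorem~\ref{flat} for $k=1$.

Let $k=3$ with $J_1J_2J_3=\pm I$, or let $(k,p)=(7,8)$. Then $\fv\oplus\fv'\oplus K$ is the negative part of the grading of $A_{n+3}$ by the simple roots $\alpha_2,\alpha_{n+2}$, or of $E_6$ by $\alpha_1,\alpha_6$. So $\cN$ carries a regular normal parabolic geometry, which is flat if its harmonic curvature vanishes \cite[Chapter~3]{CS}. By Kostant's theorem, the components of harmonic curvature correspond to the words $w=s_is_j$ in the Hasse diagram. The homogeneity is the degree of $\alpha_i+s_i\alpha_j-w\tilde\alpha$, where $\tilde\alpha$ is the highest root. It is zero except for $s_2s_1$ and $s_{n+2}s_{n+3}$ in type $A$, where it is one. These two components are the brackets $\Lambda^2\cD\to\cD'$ and $\Lambda^2\cD'\to\cD$, which vanish by integrability.

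In the next two subsections the module is therefore generic.

\subsection{The torsion of weight one}

At any point of $\cN$ there are coordinates $(c,X)$ and $(c',U)$ on the two factors in which $\cN$ is given by
\begin{equation}\label{nf}
c+c'=\mu(X,U)+\Psi(X,U)+\Psi'(X,U)+(\text{weight}\ge4).
\end{equation}
Here $\Psi$ has bidegree $(2,1)$ and $\Psi'$ has bidegree $(1,2)$. To obtain this, straighten the two fibers through the point, and absorb the terms $cX$ and $c'U$ into $c$ and $c'$.

\begin{lem}\label{tors}
The coordinates can be chosen so that $\Psi=\Psi'=0$.
\end{lem}

\begin{proof}
Let $\la$ be null. The cone $\Sigma'_0$ is parametrized by the points $X$ of the fiber over $y=0$ and by vectors near $\la$. By \eqref{nf}, its second fundamental form in the direction $U\in P'$, on the tangent vector with parameters $(e,X)$, is a fixed multiple of $e\cdot\mu(X,U)+\la\cdot\Psi(X,U)$.

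Apply Proposition~\ref{ball} with $l=k-1$. The excluded equality $l=n+2$ means $p=2k-6$, which happens only for $(k,p)=(7,8)$. The complement obtained is a graph $e=-\eta_\la(X)$ over $\fv/P$. By \eqref{II},
\begin{equation}\label{eta}
\la\cdot\Psi(X,U)=\eta_\la(X)\cdot\mu(X,U)\quad(U\in P'),\qquad\eta_\la|_P=0 .
\end{equation}
By Lemma~\ref{syz}(i), $\eta_\la$ is unique modulo $\la$. So the solvability of \eqref{eta} is the vanishing of a holomorphic section of a vector bundle. It therefore extends from real points to all points of $\cN$ and all null $\la$.

For each $X$, the class of $\eta_\la(X)$ is a section of $T\mathbf P(K)$ over the null quadric. The quadric has $H^1(\mathcal O)=0$, so the Euler sequence gives $\eta_\la(X)\equiv B(X)\la$, with $B\colon\fv\to\gl(K)$ linear. The condition on $P$ says that $B(\ga_\la U)\la=f(\la,U)\la+q(\la)LU$, with $f$ bilinear and $L\colon\fv'\to K$ linear. Putting $U=\ga_\la X$ and dividing by $q(\la)$ gives $B(X)\la\equiv L\ga_\la X$ modulo $\la$. Hence the $\la$-component of $\Psi-\mu(X,L^T\mu(X,U))$ vanishes for $U\in P'$. A further division by $q(\la)$ gives
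\[
\Psi=\mu\big(X,L^T\mu(X,U)\big)+\mu(Q(X),U),
\]
with $Q$ quadratic. This is removed by replacing $X$ by $X+Q(X)$ and $U$ by $U+L^Tc'$, and absorbing a term $cX$ into $c$. The term $\Psi'$ is treated in the same way.
\end{proof}

Choose a complement to $\cD+\cD'$ and a holomorphic connection $\nabla$ that preserves the splitting and the Levi form. We identify the tangent spaces with $\fv\oplus\fv'\oplus K$, with weights $1,1,2$. The curvature $R$ then has values in $\fg$, and the torsion $T$ has weight zero part $T(X,U)=\mu(X,U)$.

Under a change of the choices, the weight one part of $T$ changes by a fixed linear function of the change. Its class in the cokernel is an invariant of weight one. By Lemma~\ref{tors}, the dilate of $\cN$ about any point is $\cN_0+O(\ep^2)$, so this invariant vanishes. We may therefore assume that $T$ has no part of weight one.

\subsection{The remaining torsion and curvature}

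For $e,e'\in K$ write
\[
T(e,X)=\tau_eX+\varsigma_eX,\qquad T(e,U)=\tau'_eU+\varsigma'_eU,
\]
where $\tau_e,\tau_e'$ preserve $\fv,\fv'$ and $\varsigma_e,\varsigma'_e$ exchange them. Let $\kappa(e,e')$ be the $K$-part of $T(e,e')$. In weight two, the first Bianchi identity gives
\begin{gather}
\big(R(X_1,U)-\tau_{\mu(X_1,U)}\big)X_2\quad\text{is symmetric in }X_1,X_2,\label{B1}\\
R(X,U)e=\kappa(\mu(X,U),e)+\mu(\tau_eX,U)+\mu(X,\tau'_eU),\label{B2}\\
R(X_1,X_2)U=\varsigma_{\mu(X_2,U)}X_1-\varsigma_{\mu(X_1,U)}X_2,\qquad R(X_1,X_2)e=\mu(X_1,\varsigma_eX_2)-\mu(X_2,\varsigma_eX_1).\label{B3}
\end{gather}
There are corresponding identities with $\fv$ and $\fv'$ exchanged. For example, $(R(X,U_1)-\tau'_{\mu(X,U_1)})U_2$ is symmetric in $U_1,U_2$. Each argument below applies to both sides.

\begin{lem}
$\varsigma=0$ and $R(X_1,X_2)=0$.
\end{lem}

\begin{proof}
Fix a null $\la$ and define $\eta(Y,X)\in K$ by $\eta(Y,X)\cdot e=\la\cdot\mu(X,\varsigma_eY)$. It vanishes for $X\in P$. For $U\in P'$ and $A\in\fg$ we have $\la\cdot A\mu(X,U)=\la\cdot\mu(X,AU)$. By \eqref{B3}, with $A=R(X_1,X_2)$, this says that
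\[
f(X_1,X_2,X_3;U)=\eta(X_1,X_2)\cdot\mu(X_3,U)+\eta(X_1,X_3)\cdot\mu(X_2,U),\qquad U\in P',
\]
is totally symmetric in the $X_i$. Put $\eta_0=\la\cdot\eta$. By \eqref{cliff}, for $X_3\in P$,
\[
f(X_1,X_2,X_3;\ga_\la Y)=2\eta_0(X_1,X_2)\langle X_3,Y\rangle,\qquad f(Y,X,X;\ga_\la X)=2\eta_0(Y,X)\langle X,X\rangle .
\]
The first formula shows that $\eta_0$ is symmetric, so it vanishes when either argument lies in $P$. Comparing the two formulas for $Y\in P$ then gives $\eta_0=0$. So $f(Y,X,X;\ga_\la X)=0$, and polarizing $f(X,X,X;\ga_\la X)=0$ gives $f=0$.

By Lemma~\ref{syz}(i), $\eta$ takes values in $\C\la$. That is, $\ga_\la\varsigma_e=0$ for all null $\la\perp e$. For $q(e)\neq0$ these $\la$ span $e^\perp$, so $\varsigma_e=0$. Now use \eqref{B3}.
\end{proof}

\begin{lem}\label{tau}
Each $\tau_e$, and each $\tau'_e$, is the restriction of an element of $\fg$.
\end{lem}

\begin{proof}
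{\it Step 1.} Fix a null $\la$. For $X\in P$, $U\in\fv'$, $e\in\la^\perp$ put
\[
t_e(X,U)=\la\cdot\mu(\tau_eX,U)+\tfrac12\la\cdot\kappa(\mu(X,U),e).
\]
Apply $\la\cdot\mu(\,\cdot\,,U)$ to \eqref{B1} with $X_1,X_2\in P$, and use \eqref{B2}. We find that $t_{\mu(X_2,U)}(X_1,U)$ is symmetric in $X_1,X_2$. This property survives subtraction of $C(\mu(X,U),e)$ for any symmetric form $C$. Since $\mu(P,P')\subset\C\la$, we can choose $C$ so that $t_e(P,P')=0$. Adding elements of $P'$ to $U$ then shows that $t_\la=0$. So $t$ descends to a map as in Lemma~\ref{syz}(ii). We conclude that $\la\cdot\mu(\tau_eX,U)$ is a linear function of $\mu(X,U)$.

Equivalently, $\ga_\la\tau_e\ga_\la=\ga_{e'}\ga_\la$ on $\fv'$ for some $e'$. Taking traces gives $e'\perp\la$, so this operator lies in $\spin(K)$.

{\it Step 2.} Let $\hat\tau_e$ be the component of $\tau_e$ orthogonal to $\spin(K)$ under the trace form. The map $A\mapsto\ga_\la A\ga_\la$ and its transpose preserve $\spin(K)$. So the map preserves the orthogonal complement, and Step~1 gives $\ga_\la\hat\tau_e\ga_\la=0$ whenever $q(\la)=\la\cdot e=0$. These two equations generate a radical ideal, so
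\[
\ga_\la\hat\tau_e\ga_\la=q(\la)C_e+2(\la\cdot e)D_\la ,
\]
with $C,D$ linear. On the null cone $\ga_\la D_\la=D_\la\ga_\la=0$. Dividing by $q$ gives $D_\la=\ga_\la b=b\ga_\la$ for an operator $b$ that exchanges $\fv$ and $\fv'$ and commutes with all $\ga_\la$. Then $\hat\tau_e-\ga_eb$ preserves every $P_\la$. These subspaces include the eigenspaces of the operators $\ga_\alpha\ga_{\alpha'}$, $\alpha\ne\alpha'$, so $\hat\tau_e-\ga_eb\in\mathfrak c$. Thus $\tau_e\equiv\ga_eb$, and similarly $\tau'_e\equiv\ga_eb'$, modulo $\fg$.

{\it Step 3.} We show that $b=0$. The identities \eqref{B1}, \eqref{B2} are linear and equivariant. Averaging over the compact spin group gives a solution with $\tau_e=\ga_eb$, $\tau_e'=\ga_eb'$ and $\kappa=0$, because $K\otimes\fg$ and $\Lambda^2K\otimes K$ have no invariants for $k\ge3$. With $\tilde b=b-b'^T$, identity \eqref{B2} becomes
\[
R(X,U)e\equiv\sum_\alpha\langle\ga_\alpha\ga_e\tilde bX,U\rangle e_\alpha\pmod e .
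\]
Let $\la_1,\la_2$ span an isotropic plane, and let $Y\in\fv'$ be annihilated by $\ga_{\la_1}$ and $\ga_{\la_2}$. Choose $X_i\in P_{\la_i}$ with $\ga_{\la_2}X_1=\ga_{\la_1}X_2=Y$. Applying $\ga_{\la_1}\ga_{\la_2}$ to \eqref{B1} and using \eqref{cliff}, we obtain
\begin{equation}\label{pure}
\sum_\alpha\ga_\alpha\tilde bY\otimes\ga_\alpha Y=2\,Y\otimes bY .
\end{equation}
Now let $Y$ be annihilated by a maximal isotropic subspace of $K$. Such vectors span $\fv'$. If $k$ is odd, the left side of \eqref{pure} vanishes, so $b=0$. If $k$ is even, it is a multiple of $\ga_*\tilde bY\otimes\ga_*Y$, so $b$ is a multiple of $\ga_*$. Then \eqref{B1} and the second part of Lemma~\ref{prol} give $R(X,U)=\tau_{\mu(X,U)}$ on $\fv$, and again $b=0$.
\end{proof}

\begin{lem}\label{Rmu}
$R(X,U)$ acts as $\tau_{\mu(X,U)}$ on $\fv$ and as $\tau'_{\mu(X,U)}$ on $\fv'$.
\end{lem}

\begin{proof}
For $k\ge5$ this follows from \eqref{B1} and Lemmas~\ref{prol} and~\ref{tau}.

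Let $k=3$. Regard $K$ as the space of $2\times2$ matrices, with $\mu(X,U)=X_+U_++U_-X_-$. Here $X_+,U_+,U_-,X_-$ have sizes $2\times r_+$, $r_+\times2$, $2\times r_-$, $r_-\times2$, with $r_\pm\ge2$. An element $(A,A',E_+,E_-)$ of $\fg$ sends them to
\[
AX_+-X_+E_+,\qquad E_+U_++U_+A',\qquad AU_--U_-E_-,\qquad E_-X_-+X_-A' .
\]
On each of these matrix spaces the prolongation consists of the maps $X_1\pi X_2+X_2\pi X_1$. Changing $\nabla_e$, we may assume $\tau=0$. Let $B_e,B'_e$ be the $A$- and $A'$-components of $\tau'_e$. Congruences below are modulo scalar matrices.

By \eqref{B1} and its counterpart, $R(X_+,U_-)$ annihilates $\fv_-$ and $\fv'_+$. So it acts on $\fv_+$ by left multiplications, which have zero prolongation. The same argument applies on $\fv'_-$, and to $R(X_-,U_+)$. Thus the mixed terms vanish.

Next, $R(X_+,U_+)$ annihilates $\fv_-$ and acts as $\tau'_\mu$ on $\fv'_-$. So it has $A'\equiv0$ and $A\equiv B_\mu$. On $\fv_+$ this says $X_+\pi\equiv B_{X_+U_+}$, which forces $\pi=U_+\upsilon$ for a $2\times2$ matrix $\upsilon$, with $B_e\equiv e\upsilon$. On $\fv'_+$ we get in the same way $\pi'=-\upsilon'X_+$ and $B'_e\equiv\upsilon'e$. When $X_+U_+=0$, the two resulting expressions for $E_+$ are $-U_+\upsilon X_+$ and $-U_+\upsilon'X_+$, so $\upsilon'=\upsilon$. Finally, $R(X_-,U_-)$ has $A\equiv0$ and $A'\equiv B'_\mu$, so on $\fv_-$ we have $\pi=\upsilon U_-$. All four prolongation terms vanish if $\upsilon=0$. With $\mu_+=X_+U_+$ and $\mu_-=U_-X_-$,
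\begin{equation}\label{ups}
\mu(R(X,U)X,U)=2(\mu_+\upsilon\mu_++\mu_-\upsilon\mu_-).
\end{equation}

Choose $X\in P_\la$ and $U\in P'_\la$ with $\mu_+=-\mu_-=\la$. By Lemma~\ref{proj}, they are tangent to a product of two lines contained in $\cN$. Extend them to coordinate fields on this surface. Then $\mu(X,U)=0$ and $\nabla_XU=\nabla_UX=0$, so $\mu(\nabla_XX,U)=\mu(X,\nabla_UU)=0$. At the base point, the first equation holds for every $U$ in the hyperplane $\mu(X,U)=0$ of $P'$. This hyperplane projects onto both summands of $P'$. It follows that $\nabla_XX\in P$, and then that $\nabla_XX\in\C X$. Therefore
\[
\mu(R(X,U)X,U)=-\mu(\nabla_U\nabla_XX,U)=\mu(\nabla_XX,\nabla_UU)=0 .
\]
By \eqref{ups}, $\la\upsilon\la=0$ on an open set of rank-one matrices $\la$. So $\upsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By Lemma~\ref{Rmu}, $\tau_e$ and $\tau'_e$ are restrictions of the same element of $\fg$. Subtract this element from $\nabla_e$. Then $\tau$, $\tau'$ and $R(X,U)$ vanish, and so does $\kappa$ by \eqref{B2}.

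In weight three, the Bianchi identity says that $R(e,X_1)X_2$ is symmetric in $X_1,X_2$, and that $R(e,X)U$ is the $\fv'$-part of $T(\mu(X,U),e)$. For $k\ge5$, Lemma~\ref{prol} shows that $R(e,X)$ vanishes on $\fv$, so it is scalar on $\fv'$. It annihilates a nonzero $U$ with $\mu(X,U)=0$, so it is zero. For $k=3$, $R(e,X_\pm)$ annihilates $\fv_\mp$ and $\fv'_\mp$, so it lies in $\mathfrak c$, and is again zero. The same holds for $R(e,U)$, and then $T(e,e')=0$. In weight four, the Bianchi identity gives $R(e,e')=0$.

Thus $R=0$ and $T=\mu$. A parallel frame satisfies the bracket relations of a fixed nilpotent Lie algebra. The same is true on $\cN_0$, so the two structures are locally isomorphic.
\end{proof}

\subsection{The classification and the fundamental solutions}

\begin{proof}[Proof of Theorem \ref{main}]
We have $d=p+k+1$ with $p$ even. So $k$ is odd when $d$ is even. The cases excluded in Theorem~\ref{flat} are among those excluded in Theorem~\ref{main}. Since $\cN$ determines $\{W=0\}$, Theorem~\ref{flat} gives
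\begin{equation}\label{equiv}
W=e^\chi\,W_0\circ(\Phi\times\Phi').
\end{equation}
The maps $\Phi,\Phi'$ preserve the weight filtration, because they preserve $\cD$ and $\cD'$ at the origin. Their weight zero parts preserve $W_0$ up to a constant, so we may assume that these parts are the identity.

The formula $\cosh^2\rho=W(x,y)/\sqrt{W(x,x)W(y,y)}$ is unaffected if we change real coordinates on $M$, or multiply $W$ by $u(x)u(y)$. We claim that such changes, equal to the identity in weight zero, make $W-W_0$ of arbitrarily high weight.

Let $\psi$ be the lowest weight part of $W-W_0$, of weight $4+j$. Suppose that the first nontrivial term of $(\Phi,\Phi',\chi)$ has weight less than $j$. It then defines a pair of vector fields whose flow multiplies $W_0$ by a unit, and composing with this flow removes the term. So \eqref{equiv} gives
\[
\psi=(\mathsf Y_x+\mathsf Y'_y)W_0+\chi_jW_0
\]
with polynomial vector fields $\mathsf Y,\mathsf Y'$ and a polynomial $\chi_j$. Since $\psi$ is real and symmetric, we may average and assume that $\mathsf Y=\mathsf Y'$ is real and that $\chi_j$ is real and symmetric. After the allowed changes, $\psi=\chi_jW_0$ with $\chi_j(x,x)=0$.

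The first variation of $\rho$ is then $\frac12\chi_j\coth\rho$. A first variation of distance is additive along geodesics. So along \eqref{geo},
\[
\chi_j(s,s')=\frac{s-s'}{1-ss'}\big(G(s)-G(s')\big)
\]
for some function $G$. The left side is rational, with poles only at the roots of $q(\ell)$. Hence the same is true of $G$, and $G(s)=G(1/s)$. For $V\ne0$ these roots lie outside the closed unit disc. So $G$ has no poles and is constant. Thus $\chi_j=0$, which proves the claim.

Let $\mathcal I$ be a scalar invariant of the curvature and its covariant derivatives, and let $\mathcal I_0$ be its constant value for $g_0$. By the claim, $\mathcal I(\delta_\ep x)-\mathcal I_0=O(\ep^j)$ for every $j$. This function is analytic in $\ep$, so it vanishes. By analyticity $\mathcal I=\mathcal I_0$ on $M$. A Riemannian manifold with constant scalar invariants is locally homogeneous, and is determined locally by their values \cite{PTV}. So $M$ is locally isometric to the Damek--Ricci space \eqref{g0}. Both are complete and simply connected, so they are isometric.
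\end{proof}

\begin{cor}
In each even dimension there are, up to scale, finitely many complete simply connected manifolds on which $-\Delta+\beta^2$, $\beta\geq0$, has spherically symmetric fundamental solutions about every point. They are homogeneous, and the noncompact ones have nonpositive curvature. On the noncompact nonflat ones, normalized as in Theorem~{\rm\ref{density}}, the decaying fundamental solution is
\[
\frac{\Gamma(\mathsf a)\Gamma(\mathsf b)}{4\pi^{d/2}\Gamma(1+\nu)}\,(\cosh\rho)^{-2\mathsf a}\,{}_2F_1\!\left(\mathsf a,\mathsf b;1+\nu;\cosh^{-2}\rho\right),
\]
where $h=\frac12(d+k-1)$, $\nu=\sqrt{h^2+\beta^2}$, $\mathsf a=\frac12(h+\nu)$ and $\mathsf b=\mathsf a-\frac12(k-1)$.
\end{cor}

\begin{proof}
The first assertions follow from Theorem~\ref{main} and \cite{BTV}. The displayed function is the familiar decaying solution of $f''+(m\coth\rho+k\tanh\rho)f'=\beta^2f$. Since $\mathsf a+\mathsf b-1-\nu=\frac d2-1$, it has the Euclidean singularity at $\rho=0$.
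\end{proof}

\begin{rem}
The exclusions in odd dimension come from the method. Proposition~\ref{ball} requires $k\ge3$, and Lemma~\ref{prol} fails for $k=4$ and for $(k,p)=(6,8),(8,16)$. We do not know whether nonhomogeneous harmonic manifolds exist in these cases.
\end{rem}

\appendix
\section{Proof of Theorem \ref{density}}\label{app}

The continuation of Jacobi tensors to a strip, and the resulting curvature bound, follow ideas of Lempert and Sz\H{o}ke \cite{LS}. The use of a polarized identity to prove single-valuedness and algebraicity follows Calabi \cite{Calabi} and Mok \cite{Mok}.

Expanding \eqref{det} shows that the translates of $\theta$ span a finite-dimensional space. So $\theta$ is an exponential polynomial \cite{Nik}, and all its derivatives are linear combinations of the entries of some $\mathbf e=(\theta,\theta',\dots,\theta^{(N)})$. Also $\theta(-t)=(-1)^m\theta(t)$.

\begin{lem}\label{alg}
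For $t>0$, $S_v(t)$ is a semialgebraic function of $(v,\mathbf e(t))$. There is a holomorphic function $D(v,t)\not\equiv0$ on the product of the complex unit sphere with $\C$ such that $S$ continues along every path in $\{D\ne0\}$.
\end{lem}

\begin{proof}
Consider real symmetric endomorphisms $Y$ of $v^\perp$ such that
\[
\theta(t)\det\big(A(t')Y+B(t')\big)=\theta(t-t')\qquad\text{for all }t' .
\]
By \eqref{det}, $Y=S(t)$ is a solution. For any solution, $\det(Y-S(t'))$ vanishes to order $m$ at $t'=t$. Since $S'>0$, this order is $\dim\ker(Y-S(t))$. So the solution is unique. Taylor expansion at $t'=0$ turns the condition into polynomial equations in $(Y,v,\mathbf e(t))$, which proves the first claim.

The domain of a semialgebraic function is a finite union of sets on each of which the function satisfies a polynomial equation that is nowhere trivial \cite[Section~2.6]{BCR}. One of these sets has a preimage of positive measure in $(v,t)$. By analyticity, each entry of $S$ therefore satisfies a nontrivial polynomial equation whose coefficients are holomorphic in $(v,t)$. Make these equations square-free, and let $D$ be the product of their leading coefficients and discriminants.
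\end{proof}

We may assume that $D$ is real on real points and divisible by $\theta(t)$. Fix a real $v$ with $D(v,\cdot)\not\equiv0$. Such $v$ form a dense open set. Let $\mathcal Z$ be the discrete zero set of $D(v,\cdot)$. Let $2b$ be the least positive number with $\theta(2\ii b)=0$, or $\infty$ if there is none, and let $\Omega=\{0<\im t<b\}$.

\begin{lem}\label{strip}
$S$ extends holomorphically to $\Omega$, with $\im S>0$. The sectional curvature is at least $-(\pi/2b)^2$, the number $b$ is finite, and $\theta$ has no zeros with $0<\im t<2b$.
\end{lem}

\begin{proof}
Continue $S$ from the positive axis along paths in $\Omega\setminus\mathcal Z$ and along their conjugates. Identity \eqref{det} holds for any two branches. With $t'=\bar t$ it shows that $\im S$ is nondegenerate. As $\im S>0$ near the real axis, it stays positive.

Let $S_1,S_2$ be two values at the same point. Then $\det(S_i-\bar S_j)$ is independent of $i,j$. Normalize $S_2=\ii I$ by a real affine congruence, and put $C=(S_1+\ii)^{-1}(S_1-\ii)$. Then $I-CC^*$ is positive with determinant one, so $C=0$. Thus $S$ is single-valued. Its isolated singularities are removable, because $\im S>0$.

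Put $\kappa=\pi/2b$. The function $z=\tanh\kappa t$ maps $\Omega$ onto the upper half-plane, and by \eqref{Sprime},
\[
S=-\frac\kappa zI+\frac{R_v+\kappa^2}{3\kappa}\,z+O(z^2).
\]
By the Nevanlinna representation, removing the pole leaves a function with nonnegative imaginary part. So $R_v\ge-\kappa^2$. If $b=\infty$, this applies with every finite width, so the curvature is nonnegative. Every geodesic is a line, so $M$ is then flat by the splitting theorem, contrary to assumption.

Finally, $S(t_1)-\overline{S(t_2)}$ has positive imaginary part for $t_1,t_2\in\Omega$, so it is invertible. By \eqref{det}, $\theta(t_1-\bar t_2)\ne0$ for $t_1,t_2\in\Omega\setminus\mathcal Z$.
\end{proof}

\begin{lem}\label{refl}
Let $t_*$ be a zero of $\theta$ of order $k$ with $\im t_*=2b$. Then $\theta(t_*-t)=(-1)^k\theta(t_*+t)$. If $t_*=t_1-\bar t_2$ with $\im t_j=b$ and $t_j\notin\mathcal Z$, then $\dim\ker(S(t_1)-\overline{S(t_2)})=k$.
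\end{lem}

\begin{proof}
Since $\im S(t_j)\ge0$, a vector in the kernel is annihilated by both imaginary parts. So the kernel is the complexification of a real subspace. For a real $e\ne0$ in it, $\im\langle Se,e\rangle$ is positive in $\Omega$ and vanishes at $t_1$. By Hopf's lemma, $\langle S'(t_1)e,e\rangle$ is real and negative. So $S'(t_1)$ is nondegenerate on the kernel. The dimension of the kernel is then the order of vanishing of the determinant, which is $k$.

Join a positive point outside $\mathcal Z$ to $t_1$ and $t_2$ by arcs in $\Omega\setminus\mathcal Z$. Let $\mathcal U$ be a thin, simply connected neighborhood of these arcs and their conjugates. Then $dt^2+(S')^{-1}$ is a holomorphic metric on the product of $\mathcal U$ with a complex neighborhood of $v$.

Consider the geodesics of this metric near the radial one, parametrized by $\mathcal U$. Those with real initial data are continuations of geodesics of $M$, and the preceding arguments apply to them. So each has exactly $k$ independent normal Jacobi fields that vanish at $\bar t_2$ and $t_1$. The real initial data form a uniqueness set, so the same holds for all nearby complex geodesics.

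Hence the exponential map at the point with parameter $\bar t_2$, restricted to the complex sphere of radius $t_*$, has constant rank $m-k$. Its image is a submanifold $N$ through the point $x$ with parameter $t_1$. By the Gauss lemma and a dimension count, the arriving velocities fill an open subset of the unit normal bundle of $N$. The normal space at $x$ is spanned by the velocity and the vectors $A(t_1)^{-T}e$, with $e$ in the kernel above. These have squares $\langle S'(t_1)e,e\rangle$. So the normal space is nondegenerate of dimension $k+1\ge2$, and its complex unit sphere is connected.

Let $\Theta$ be the Jacobian of the normal exponential map on this space. For $\nu$ in an open subset of the unit sphere, spheres about the initial point are tubes about $N$, so $t^k\Theta(t\nu)=c\,\theta(t_*+t)$. Here $c$ is fixed by $\Theta(0)=1$. Each homogeneous Taylor term of $\Theta$ is therefore constant on the whole unit sphere. Replacing $\nu$ by $-\nu$ shows that the odd terms vanish, which gives the reflection formula.
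\end{proof}

If $2\ii b$ and $r+2\ii b$ are both zeros, with $r$ real, then the two reflections give $\theta(2r)=0$, so $r=0$. Rescale so that $b=\pi/4$. By Lemmas~\ref{strip} and~\ref{refl} and the parity of $\theta$, the zeros of $\theta$ are the points of $\ii\pi\mathbf Z$, of order $m$, and those of $\frac{\ii\pi}2+\ii\pi\mathbf Z$, of some order $1\le k\le m$. So $\theta/(\sinh^mt\cosh^kt)$ is an even entire function of exponential type without zeros. It equals $1$ at $0$, hence is identically $1$. This proves (i). Part (ii) now follows from Lemma~\ref{alg}, and part (iii) from Lemmas~\ref{strip} and~\ref{refl} with $t_1=t_2$. \qed

\end{document}
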